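\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\FZ}{\mathbb{Z}}
\newcommand{\FQ}{\mathbb{Q}}
\newcommand{\FA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fr}{\operatorname{Fr}}

\title[Small class numbers of real quadratic function fields]
{Small class numbers of real quadratic function fields in
characteristic two and the Hodge index theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

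\begin{document}

\begin{abstract}
We prove a power saving toward Gauss's class number one conjecture over
$\FF_q(T)$, for every fixed $q=2^f\ge 8$. There are infinitely many real
quadratic extensions $K$ whose class number and regulator satisfy
$h_K\le |D_K|^{1/\sqrt q+o(1)}$ and $R_K\ge |D_K|^{1/2-1/\sqrt q-o(1)}$.

The fields come from explicit families on which the zeta function is constant.
Their regulators are bounded below by the orders of certain points on a
supersingular elliptic curve. These points form a set of polylogarithmic size in
the group containing them. We bound character sums over this set by the Hodge
index theorem on a covering of a toric surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a real quadratic field. By this we mean either a real quadratic number
field, or a separable geometric quadratic extension of $\FF_q(T)$, with $q$ fixed,
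in which the infinite place splits. Write $h_K$ for its ideal class number, $R_K$
for its regulator and $|D_K|$ for the norm of its discriminant. The class number
formula, together with the estimates of Siegel and Weil, gives
\begin{equation}\label{product}
h_KR_K=|D_K|^{1/2+o(1)}.
\end{equation}
Gauss conjectured that $h_K=1$ for infinitely many real quadratic number fields,
and the same is conjectured over every $\FF_q(T)$ (see \cite{AB}). The difficulty
is to separate the two factors in \eqref{product}. Zero-free regions, including
the recent half-plane of \cite{OA}, bear on the product alone.

The factors can be separated when the regulator is small. This happens for fields
of Richaud--Degert type, and more generally for polynomial families with continued
fractions of fixed period. Bir\'o \cite{Bi} solved the class number one problem for
$\FQ(\sqrt{n^2+4})$ by means of partial zeta values at $s=0$. Jun and Lee \cite{JL}
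showed that in such families the partial zeta values at all nonpositive integers
are polynomials in the parameter. But here $h_K=|D_K|^{1/2+o(1)}$. As is stressed
in the introduction of \cite{JL}, the obstacle to Gauss's conjecture is the lack of
control of the regulator outside these families.

In the opposite direction little is known. Published constructions of large
regulators, beginning with Yamamoto's $R_K\gg(\log D_K)^3$ \cite{Ya}, reach only
fixed powers of the logarithm. For function fields, Lachaud and Vl\u adu\c t
\cite{LV} treated versions of the problem with extensions of unbounded degree.
Le Brigand \cite{LB} gave many examples of class number one in characteristic two,
and Aubry and Blache \cite{AB} verified a necessary condition for the conjecture.
To our knowledge, no infinite sequence of real quadratic fields with
$h_K\le |D_K|^{1/2-\delta}$, $\delta>0$, has been found over $\FQ$ or over any
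fixed $\FF_q(T)$.

In this article we construct such sequences, with $\delta$ close to $1/2$ when $q$
is large.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $q=2^f\ge 8$.
For every $m\ge 3$ there is a real quadratic extension $K$ of $\FF_q(T)$ of genus
$2^m$ such that
$$
h_K\le Cq^2\,|D_K|^{1/\sqrt q}\log|D_K|,\qquad
R_K\ge \frac{|D_K|^{1/2-1/\sqrt q}}{Cq^3\log|D_K|}.
$$
In fact these inequalities hold for the geometric means of $h_K$ and $R_K$ over the
family $\{K_\alpha\}$ of Sec.~\ref{fields}.
\end{thm}

Thus the regulator is exponential in the genus. The theorem does not settle
Gauss's conjecture: for fixed $q$ the exponent $1/\sqrt q$ is positive, and we
prove nothing about number fields or odd characteristic.

We deduce Thm.~\ref{main} from an estimate for very short character sums. Let $k$
be an algebraic closure of $\FF_q$, and let $E$ be the elliptic curve $y^2+y=u^3$.
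Put $e=0$ if $f$ is odd and $e=1$ if $f$ is even. Fix $m\ge3$ and a primitive
polynomial $\phi=\sum\phi_it^i\in\FF_2[t]$ of degree $m$. Set
$$
n=2^m-1,\qquad N=q^n+1,\qquad
V=\Big\{z\in k:\sum_i\phi_iz^{q^i}=0\Big\},
$$
$$
\cA=\{c+z:\ c^q=c+e,\ z\in V\},\qquad X=\{(u,y)\in E(k):u\in\cA\}.
$$
The set $X$ has $2q^{m+1}$ elements. It lies in the union of two cyclic subgroups
$G_+,G_-\subset E(k)$ of order $N$, defined in Sec.~\ref{elliptic}.

\begin{thm}\label{second}
Let $q\ge8$. There is a subset $X'\subset X$ with $|X'|\ge(1-2^{-m})|X|$ such that,
for $s=\pm$ and every nontrivial character $\chi$ of $G_s$,
$$
\Big|\sum_{P\in X'\cap G_s}\chi(P)\Big|\le\frac{2}{\sqrt q}\,|X'\cap G_s|.
$$
\end{thm}

For fixed $q$ these sums have only $O((\log N)^f)$ terms, so bounds of size
$\sqrt N$ say nothing about them.

Several ingredients of the proof come from earlier work. The curves of the fields
$K_\alpha$ are of the type studied by van der Geer and van der Vlugt \cite{GV}; see
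\cite{ITT} for their zeta functions. They arise from $E$ as in the Weil descent of
Gaudry, Hess and Smart \cite{GHS}, where the genus is governed by the additive span
of a set of conjugates. We deform the Frobenius map of $E$ in a pencil of
correspondences modelled on the pencils of Moret-Bailly \cite{MB}. The equations
obtained resemble those of the Drinfeld modular towers in \cite{BBGS}.

The closest idea is Ihara's theorem \cite{Ih} on coverings of modular curves that
split at the supersingular points. There too, a covering becomes trivial on two
curves crossing at a distinguished finite set. The use of the Hodge index theorem
for Lefschetz-type statements is also well known (see \cite{Bo}), as is its use for
the Weil bound \cite[Ex.~V.1.10]{Ha}. Our argument departs from Ihara's in two ways.
First, the two curves do not form a fibre of a surface. The product of their
self-intersections is only $4/q$ times the square of their intersection number.
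Second, we apply the index theorem to one character at a time, which turns this
ratio into cancellation.

The paper is arranged as follows. In Sec.~\ref{family} we define the fields and
compare their regulators with the orders of the points of $X$. In
Sec.~\ref{chains}--\ref{cones} we realize $X$ as a fibre of an \'etale covering of
the plane and study this covering at infinity. Thm.~\ref{second} is proved in
Sec.~\ref{sums}, using a connectedness statement whose proof is postponed to
Sec.~\ref{connected}. Sec.~\ref{application} contains the proof of Thm.~\ref{main}
and examples.

\section{A family of real quadratic function fields}\label{family}

In this section $q=2^f$ may be any power of $2$ with $f\ge1$.

\subsection{Class number and regulator}

Let $K/\FF_q(T)$ be real quadratic of genus $g$, with Jacobian $J$ and infinite
places $\infty_\pm$. Then $h_K$ is the class number of the integral closure of
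$\FF_q[T]$, and $R_K$ is the order of $\infty_+-\infty_-$ in $J(\FF_q)$. We have
\begin{equation}\label{hR}
h_KR_K=|J(\FF_q)|,\qquad |D_K|=q^{2g+2}.
\end{equation}
For the first formula see \cite[Ch.~14]{Ro}. The second is the Riemann--Hurwitz
formula.

For $H_1,H_2\in k[x]$ we write $H_1\sim H_2$ if $H_1+H_2=H^2+H$ with $H\in k[x]$.
If $H_1$ is equivalent to a polynomial of odd degree $2g+1$, then the curve
$y^2+y=H_1(x)$ is irreducible of genus $g$.

\begin{lem}\label{degree}
Let $A=\sum_{i=i_0}^{i_1}a_ix^{2^i}\in k[x]$ with $a_{i_0}a_{i_1}\ne0$, and let $A'$
be an additive polynomial plus a constant. Then $A^3+A'$ is equivalent to a
polynomial of degree $2^{i_1-i_0+1}+1$.
\end{lem}

\begin{proof}
We have $A^3=\sum a_i^2a_jx^{2^{i+1}+2^j}$. A term with $j\ne i+1$ is equivalent to
a multiple of $x^{2^{|i+1-j|}+1}$. The other terms, and $A'$, are equivalent to
polynomials of degree at most one. The maximum of $|i+1-j|$ is $i_1-i_0+1$, and it
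is attained only at $(i,j)=(i_1,i_0)$.
\end{proof}

\subsection{The elliptic curve}\label{elliptic}

On $E$ we have $-(u,y)=(u,y+1)$. The Frobenius $\pi(u,y)=(u^2,y^2)$ satisfies
$\pi^2=-2$, because $|E(\FF_2)|=3$. The automorphism
$\iota(u,y)=(u+1,y+u+\zeta)$, where $\zeta^2+\zeta=1$, satisfies $\iota^2=-1$. Put
$$
F=\iota^e\pi^f,\qquad G_s=\ker(F^n-s)\quad(s=\pm1).
$$
Then $F^2=-q$, and $F$ acts on abscissas by $u\mapsto u^q+e$.

As $n$ is odd, $F^n$ has trace $0$ and degree $q^n$. Hence $|G_s|=N$, which is odd.
The group $G_s$ is cyclic. Indeed, if it contained $E[\ell]$ for a prime $\ell$,
the trace of $F^n$ would be congruent to $2s$ modulo $\ell$.

Since $\phi(1)=1$, we have $V\cap\FF_q=0$. So an element of $\cA$ is uniquely of
the form $c+z$, and $|\cA|=q^{m+1}$. If $P\in X$ has abscissa $c+z$, then $F^jP$ has
abscissa $c+z^{q^j}$. As $\phi$ divides $t^n-1$, we get $F^nP=\pm P$. Thus $P$ lies
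in exactly one of the groups $G_s$, and we define
$$
\operatorname{ind}(P)=[G_s:\langle P\rangle].
$$

\subsection{The fields}\label{fields}

Let $\cA^*$ be the set of $\alpha=c+z\in\cA$ with $z\ne0$, and let
$\alpha\in\cA^*$. Since $\phi$ is primitive,
$$
W=\{0,z,z^q,\dots,z^{q^{n-1}}\}
$$
is an additive group of order $2^m$. The additive map
$\lambda(\beta)=\beta^2+\beta^{1/2}$ has kernel $\FF_4$. It is injective on $W$,
because a nonzero element of $W$ has $n\ge7$ conjugates over $\FF_q$. Therefore
\begin{equation}\label{li}
\prod_{\beta\in W}(x+\lambda(\beta))=\sum_{i=0}^m(l_ix)^{2^{m-i}}
\end{equation}
with $l_i\in\FF_q$ and $l_0l_m\neq0$. Also $\lambda(c)\in\FF_q$, since
$\lambda(e)=0$. Let $C_\alpha$ be the smooth projective curve over $\FF_q$ given by
$$
y^2+y=L(x)^3+\lambda(c)L(x),\qquad L(x)=\sum_{i=0}^ml_ix^{2^i}.
$$
It has genus $2^m$ by Lemma~\ref{degree}. Let $K_\alpha$ be its function field, and
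put $T=1/x$. Then $K_\alpha/\FF_q(T)$ is real quadratic, with $\infty_+=(0,0)$ and
$\infty_-=(0,1)$.

\subsection{Comparison with the elliptic curve}

\begin{prop}\label{compare}
Let $P\in X$ have abscissa $\alpha\in\cA^*$, and let $K=K_\alpha$. The numerator of
the zeta function of $K$ is $(1+qt^2)(1+q^nt^{2n})$, and the order of $P$ divides
$R_K$. In particular
$$
h_KR_K=(q+1)N,\qquad h_K\le(q+1)\operatorname{ind}(P).
$$
\end{prop}

\begin{proof}
For $\beta\in W$, equation \eqref{li} gives
$\sum_i(l_i\lambda(\beta))^{2^{-i}}=0$. Hence there is a unique additive polynomial
$B_\beta$ with $B_\beta^2+B_\beta=\lambda(\beta)L$. It depends additively on
$\beta$, and it has degree $2^{m-1}$ if $\beta\ne0$. For $u=c+\beta$, put
$H=B_\beta+u^{1/2}L$. Then
$$
(L+u)^3=L^3+\lambda(c)L+H^2+H+u^3.
$$
So each point $Q=(u,y_Q)\in E(k)$ with $u\in c+W$ defines a nonconstant morphism
$$
\varphi_Q:C_\alpha\to E,\qquad (x,y)\mapsto(L(x)+u,\ y+H(x)+y_Q).
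$$
It sends $\infty_\pm$ to $\pm Q$. Taking $Q=P$, we get $2R_KP=0$. Since $P$ has odd
order, this order divides $R_K$.

The group $\ker L$, of order $2^m$, acts on $C_\alpha$ by translating $x$, and
$$
\varphi_Q(x+\xi,y)=(-1)^{B_\beta(\xi)}\varphi_Q(x,y)\qquad(\xi\in\ker L).
$$
Distinct $\beta$ give distinct characters of $\ker L$, because
$\deg B_\beta<2^m$. By counting dimensions, the geometric cohomology
$H^1(C_\alpha,\FQ_3)$ is the direct sum of the $2^m$ planes
$\varphi_Q^*H^1(E,\FQ_3)$, one for each $\beta$.

Let $\Fr$ be the $q$-th power Frobenius of $C_\alpha$. Then
$\varphi_{FQ}\circ\Fr=F\circ\varphi_Q$, since both sides have the same abscissa and
send $\infty_+$ to $FQ\ne-FQ$. Thus $\Fr$ acts as $\pm F$ on the plane with
$\beta=0$. It permutes the other $n$ planes cyclically, and $\Fr^n$ acts on each of
them as $\pm F^n$. This gives the numerator of the zeta function. The last
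assertions follow from \eqref{hR}.
\end{proof}

\section{Closed chains of correspondences}\label{chains}

From now on $q\ge8$, and all schemes are over $k$. Put
$$
r=q/4\ge2,\qquad \theta=\iota^e\pi^{f-2}.
$$
Then $F=\theta\pi^2$, and $\theta$ acts on abscissas by $u\mapsto u^r+e$. A
\emph{valued field} will mean an extension of $k$ with a nonarchimedean absolute
value. A bar denotes reduction to the residue field. On points of $E$, reduction is
a homomorphism commuting with $\pi$ and $\iota$.

\subsection{A deformation of Frobenius}

Define
$$
\Gamma_d(u,v)=u^2+v+d^2(u+v^2)+d.
$$
If $P=(u,y)$ is a point of $E$ and $\Gamma_d(u,v)=0$, we put
$$
Q=\big(v,\ y+uv+d(u+v^2)\big)
$$
and write $P\xrightarrow{d}Q$.

\begin{lem}\label{local}
The point $Q$ lies on $E$, and $Q=\pi P$ if $d=0$. Over a valued field, if $|d|<1$
and $|d^2v|<1$, then $\bar Q=\pi\bar P$.
\end{lem}

\begin{proof}
For $h=d(u+v^2)$, the equation $\Gamma_d=0$ gives
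$$
h^2+h=(u+v^2)(u^2+v)=u^3+v^3+(uv)^2+uv.
$$
Hence $Q\in E$. If $d=0$, then $v=u^2$ and $y+uv=y+u^3=y^2$.

For the last claim, write the equation as $u^2+d^2u=v(1+d^2v)+d$. It shows that
$|u|>1$ if and only if $|v|>1$. In that case $P$ and $Q$ both reduce to $0$.
Otherwise all coordinates are integral, and we apply the case $d=0$ over the
residue field.
\end{proof}

\subsection{The surface of closed chains}

Let $\psi=(t+1)\phi=\sum\psi_it^i$. Let $M\cong\FA^{m+1}$ be the space of sequences
$(x_j)_{j\in\FZ}$ with $\sum_i\psi_ix_{i+j}=0$ for all $j$. These sequences have
period $n$. The space $M$ is stable under the shift and under termwise squaring. It
is the direct sum of the constant sequences and the space $M_\phi$ of sequences
satisfying the recurrence given by $\phi$.

Let $\FA^2$ have coordinates $a,b$. Define $U\subset\FA^2\times M^3$ by the
following equations on $(u,v,w)\in M^3$:
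\begin{equation}\label{chain}
\Gamma_a(u_j,v_j)=0,\qquad \Gamma_b(v_j,w_j)=0,\qquad u_{j+1}+w_j^r+e=0
\qquad(j\in\FZ).
\end{equation}

Over a valued field we write $\|a\|=\max(1,|a|)$ for an element, and
$\|u\|=\max_j\|u_j\|$ for a sequence. The equations \eqref{chain} give
\begin{equation}\label{sizes}
\begin{split}
\|u\|&\le\max\big(\|a\|^2,\ |a|\,\|v\|,\ \|v\|^{1/2}\big),\\
\|v\|&\le\max\big(\|b\|^2,\ |b|\,\|w\|,\ \|w\|^{1/2}\big),\qquad \|u\|=\|w\|^r.
\end{split}
\end{equation}

\begin{lem}\label{bounds}
For a point of $U$ over a valued field, the following hold.
\begin{enumerate}
\item If $|a|\,\|b\|\le1$, then $\|v\|\le\|b\|^2$.
\item If $|b|\le1$, then $\|u\|\le\|a\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $\|v\|>\|b\|^2$. By \eqref{sizes}, $\|v\|\le\|b\|\,\|w\|$. So
$\|w\|>\|b\|\ge1$ and $\|v\|\le\|w\|^2$. Now \eqref{sizes} gives
$\|w\|^r=\|u\|\le\|w\|$, which is impossible.

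(2) Suppose $\|u\|>\|a\|^2$. Then $\|u\|\le\|a\|\,\|v\|$, so $\|v\|>\|a\|$ and
$\|u\|<\|v\|^2$. But $|b|\le1$ gives $\|v\|\le\|w\|$, so that
$\|v\|^2\le\|w\|^r=\|u\|$.
\end{proof}

Let $Y\to U$ be the \'etale double covering $y_0^2+y_0=u_0^3$. Starting from
$P_0=(u_0,y_0)$, we define morphisms $P_j,Q_j,S_j:Y\to E$, with abscissas
$u_j,v_j,w_j$, by
$$
P_j\xrightarrow{a}Q_j\xrightarrow{b}S_j,\qquad P_{j+1}=\theta S_j\qquad(j\ge0).
$$

\begin{prop}\label{etale}
The maps $U\to\FA^2$ and $Y\to\FA^2$ are finite \'etale, of degrees $q^{m+1}$ and
$2q^{m+1}$. The morphism $P_0$ identifies the fibre of $Y$ over the origin with
$X$. On this fibre $P_j=F^jP_0$.
\end{prop}

\begin{proof}
The three left sides in \eqref{chain} are sequences in $M$. So $U$ is the zero
locus of a map $\FA^2\times M^3\to M^3$. As $r$ is even, its differential along
$M^3$ is
$$
(du,dv,dw)\mapsto(dv_j+a^2du_j,\ dw_j+b^2dv_j,\ du_{j+1})_j.
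$$
This is invertible, so $U$ is \'etale over $\FA^2$. If $|a|,|b|\le1$, then $u,v,w$
are integral by Lemma~\ref{bounds}. By the valuative criterion the affine morphism
$U\to\FA^2$ is proper, hence finite.

At the origin the equations become $v_j=u_j^2$, $w_j=u_j^4$, $u_{j+1}=u_j^q+e$. We
decompose $u$ into a constant sequence and an element of $M_\phi$, and find that
the solutions are $u_j=c+z^{q^j}$ with $c+z\in\cA$. The remaining claims follow.
\end{proof}

\subsection{The Lang covering}\label{lang}

Let $Y_0$ be a connected component of $Y$, and let $X_0\subset X$ be its fibre over
the origin. Since $u_n=u_0$, we have $P_n=sP_0$ on $Y_0$ for a fixed sign $s$. Thus
$X_0\subset G:=G_s$. Consider
$$
\Lambda:E^n\to E^n,\qquad
(\Xi_0,\dots,\Xi_{n-1})\mapsto(\Xi_{j+1}-F\Xi_j)_{0\le j<n},
\quad\text{where }\Xi_n:=s\Xi_0.
$$
As $F$ is inseparable, $\Lambda$ is an \'etale isogeny. We identify its kernel with
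$G$ by the coordinate $\Xi_0$. Define three morphisms $Y_0\to E^n$ by
$$
\mathbf P=(P_j)_j,\qquad \Phi=\big(\theta\pi(Q_j-\pi P_j)\big)_j,\qquad
\Phi'=\big(\theta(S_j-\pi Q_j)\big)_j.
$$
They satisfy $\Lambda\mathbf P=\Phi+\Phi'$. Let
$$
\widetilde Y_0=\{(\eta,\Xi)\in Y_0\times E^n:\ \Lambda\Xi=\Phi(\eta)\}.
$$
This is an \'etale $G$-torsor over $Y_0$. If we put $\Xi'=\mathbf P-\Xi$, then on
$\widetilde Y_0$
\begin{equation}\label{split}
\Lambda\Xi=\Phi,\qquad \Lambda\Xi'=\Phi',\qquad \Xi+\Xi'=\mathbf P.
\end{equation}
We call $Y_0$ \emph{good} if $\widetilde Y_0$ is connected. The next statement is
proved in Sec.~\ref{connected}.

\begin{prop}\label{good}
The good components of $Y$ have total degree at least $(1-2^{-m})|X|$ over $\FA^2$.
\end{prop}

\section{Cones and behavior at infinity}\label{cones}

By Lemma~\ref{local}, $\Phi$ vanishes over the line $a=0$ and $\Phi'$ vanishes over
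the line $b=0$. We now choose a compactification of $\FA^2$ in which this remains
true at infinity.

Let $\Sigma$ be the projective toric surface whose fan has the four rays
$$
(1,-1),\qquad(1,0),\qquad(0,1),\qquad(-r,1).
$$
The cone spanned by $(1,0)$ and $(0,1)$ gives the open subset $\FA^2$. Let $D$ and
$D'$ be the closures of the lines $a=0$ and $b=0$. They belong to the rays $(1,0)$
and $(0,1)$, they are $\FQ$-Cartier, and they meet only at the origin. For
consecutive rays $\nu_-,\nu,\nu_+$, the divisor of $\nu$ has self-intersection
$-\det(\nu_-,\nu_+)/(\det(\nu_-,\nu)\det(\nu,\nu_+))$ (cf.~\cite[\S5.1]{Fu}). Hence
\begin{equation}\label{self}
D\cdot D=-1,\qquad D'\cdot D'=-1/r.
\end{equation}

\begin{lem}\label{tube}
Consider a point of $Y_0$ over a valued field. If its image in $\Sigma$ reduces to
a point of $D$, then $\bar\Phi=0$. If it reduces to a point of $D'$, then
$\bar\Phi'=0$.
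\end{lem}

\begin{proof}
The functions $a$ and $ab$ are regular on the two toric charts that cover $D$, and
they vanish on $D$. So in the first case $|a|\,\|b\|<1$. Lemma~\ref{bounds}(1)
gives $|a^2v_j|<1$, and then $\bar Q_j=\pi\bar P_j$ by Lemma~\ref{local}.

Likewise $b$ and $ab^r$ are regular on the two charts that cover $D'$, and they
vanish on $D'$. So in the second case $\|a\|\,|b|^r<1$. Lemma~\ref{bounds}(2) gives
$$
|b^2w_j|^r\le|b|^{2r}\|u\|\le|b|^{2r}\|a\|^2<1,
$$
and then $\bar S_j=\pi\bar Q_j$ by Lemma~\ref{local}.
\end{proof}

\section{Character sums and the Hodge index theorem}\label{sums}

\begin{prop}\label{bias}
Let $Y_0$ be a good component, with $X_0\subset G$ as in Sec.~\ref{lang}. For every
nontrivial character $\chi$ of $G$,
$$
\Big|\sum_{P\in X_0}\chi(P)\Big|\le\frac{|X_0|}{\sqrt r}.
$$
\end{prop}

\begin{proof}
The surface $\widetilde Y_0$ is smooth and connected. We normalize $\Sigma$ in its
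function field and resolve the singularities \cite{Li}. This gives a smooth
connected projective surface $Z$ and a morphism $p:Z\to\Sigma$ of degree $N|X_0|$,
with $p^{-1}(\FA^2)=\widetilde Y_0$. A rational map from a smooth variety to an
abelian variety is a morphism \cite[Thm.~3.1]{Mi}. So all the maps in \eqref{split}
extend to $Z$.

Apply Lemma~\ref{tube} to the valuation attached to an irreducible component of
$p^*D$. We see that $\Phi$ vanishes on this component, so that $\Xi$ is constant on
it, with value in $G$. In the same way $\Xi'$ is constant on each component of
$p^*D'$. Grouping the components by these values, we write
$$
p^*D=\sum_{\gamma\in G}A_\gamma,\qquad p^*D'=\sum_{\gamma\in G}A'_\gamma.
$$
The $\FQ$-divisors $A_\gamma$ have pairwise disjoint supports, and so do the
$A'_\gamma$.

On $\widetilde Y_0$, the divisor $A_\gamma$ is the reduced curve
$\{a=0,\ \Xi=\gamma\}$. It maps isomorphically onto the curve $\{a=0\}$ of $Y_0$.
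Any other component of $A_\gamma$ is contracted by $p$. Therefore
\begin{equation}\label{push}
p_*A_\gamma=|X_0|\,D,\qquad\text{and similarly}\qquad p_*A'_\gamma=|X_0|\,D'.
\end{equation}
The divisors $A_\gamma$ and $A'_{\gamma'}$ can meet only over the origin, where $p$
is \'etale. The points of $Z$ over the origin are the pairs
$(P,\Xi)\in X_0\times G$, and $\Xi+\Xi'=P$ there. Hence
\begin{equation}\label{graph}
A_\gamma\cdot A'_{\gamma'}=
\begin{cases}1&\text{if }\gamma+\gamma'\in X_0,\\0&\text{otherwise.}\end{cases}
\end{equation}

Now form the divisors with complex coefficients
$A=\sum\chi(\gamma)A_\gamma$ and $A'=\sum\chi(\gamma)A'_\gamma$, and let $^*$
denote conjugation of coefficients. By \eqref{self}, \eqref{graph} and the
disjointness of supports,
$$
A\cdot A^*=-N|X_0|,\qquad A'\cdot A'^*=-\frac{N|X_0|}{r},\qquad
A\cdot A'=N\sum_{P\in X_0}\chi(P).
$$
Let $H$ be an ample divisor on $\Sigma$, so that $(p^*H)^2>0$. As $\chi$ is
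nontrivial, \eqref{push} shows that $A$ and $A'^*$ are orthogonal to $p^*H$.

By the Hodge index theorem \cite[V.1.9]{Ha}, the intersection form of $Z$ has
exactly one positive eigenvalue. So the Hermitian form $(B,B')\mapsto B\cdot B'^*$
is negative semidefinite on the orthogonal complement of $p^*H$. The
Cauchy--Schwarz inequality gives
$$
|A\cdot A'|^2\le(A\cdot A^*)(A'\cdot A'^*)=N^2|X_0|^2/r,
$$
which is the assertion.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{second}]
Let $X'$ be the union of the sets $X_0$ over the good components. Apply
Prop.~\ref{good} and Prop.~\ref{bias}, and recall that $r=q/4$.
\end{proof}

\section{Connectedness part}\label{connected}

It remains to prove Prop.~\ref{good}. We pass to a place of $k(a,b)$ at which the
chains become explicit, and we show that the decomposition group of this place
already produces all of $G$.

\subsection{A degeneration}

Put $\rho=ab^2+b$, so that $k(a,b)=k(\rho,b)$. Take an absolute value on this field
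that is trivial on $k(\rho)$ and has $|b|>1$. Then $|a|=|b|^{-1}$. Extend it to an
algebraic closure $\Omega$. The residue field $\Omega_0$ is an algebraic closure of
$k(\rho)$. The decomposition group $\cD\subset\Aut(\Omega/k(a,b))$ maps onto
$\Aut(\Omega_0/k(\rho))$. We write $U_\Omega$ and $Y_\Omega$ for the sets of
$\Omega$-points over the generic point $(a,b)$.

\begin{lem}\label{limit}
For $(u,v,w)\in U_\Omega$ there is a unique sequence $\epsilon\in M(\FF_2)$ such
that all $u_j$, $w_j$ and $v_j+\epsilon_jb^2$ are integral. Moreover
\begin{equation}\label{rec}
\bar u_{j+1}=\bar u_j^r+\epsilon_j\rho^r+e.
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{bounds}(1), $\|v\|\le|b|^2$. So \eqref{sizes} gives $\|u\|\le|b|$ and
$\|w\|<|b|$. Dividing $\Gamma_b(v_j,w_j)=0$ by $b^4$, we see that $v_j/b^2$ reduces
to some $\epsilon_j\in\FF_2$. Since $v\in M$, also $\epsilon\in M$.

Put $v_j'=v_j+\epsilon_jb^2$, so that $|v_j'|<|b|^2$. The first two equations of
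\eqref{chain} become
\begin{equation}\label{new}
\begin{split}
u_j^2+a^2u_j&=v_j'(1+a^2v_j')+\epsilon_j\rho^2+a,\\
v_j'(1+b^{-2}v_j')&=w_j^2+b^{-2}w_j+b^{-1}.
\end{split}
\end{equation}
Both parentheses reduce to $1$. Hence $\|u\|^2\le\|v'\|\le\|w\|^2$. As
$\|u\|=\|w\|^r$, all three norms equal $1$. Reducing \eqref{new} gives
$\bar w_j=\bar u_j+\epsilon_j\rho$, and \eqref{rec} follows.
\end{proof}

\begin{lem}\label{two}
Every $\epsilon\in M(\FF_2)$ occurs for the same number of points of $U_\Omega$.
The group $\cD$ acts on $Y_\Omega$ through a $2$-group.
\end{lem}

\begin{proof}
Deleting the constant terms $a,b,e$ from \eqref{chain} gives a system of additive
equations. Let $\cH$ be its group of solutions in $M(\Omega)^3$. Then $U_\Omega$ is
a coset of $\cH$, so $|\cH|=q^{m+1}$. By taking differences, Lemma~\ref{limit}
holds for $\cH$ with $e$ omitted. We filter $\cH$ in three steps.

First, $\epsilon$ is a homomorphism $\cH\to M(\FF_2)$. Let $\cH_1$ be its kernel.

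On $\cH_1$ we have $\bar u_{j+1}=\bar u_j^r$. So $\bar u$ is determined by
$\bar u_0$, which is a root of $\sum\psi_ix^{r^i}$. Thus $\bar u_0$ is a
homomorphism $\cH_1\to k$ with at most $r^{m+1}$ values. Let $\cH_2$ be its kernel.

For a nonzero element of $\cH_2$ we have $|v_j|\le1$, and the additive equations
give
$$
|w_j^2+b^{-2}w_j|=|v_j|=|u_j^2+a^2u_j|,\qquad u_{j+1}=w_j^r.
$$
So $\omega=\max|w_j|$ satisfies $0<\omega<1$, and for all $j$
$$
|w_j^2+b^{-2}w_j|\le\max(\omega^{2r},|b|^{-2}\omega^r)<\max(\omega^2,|b|^{-2}\omega).
$$
Taking $j$ with $|w_j|=\omega$, we find $\omega=|b|^{-2}$. The inequality then
shows that each $b^2w_j$ reduces to an element of $\FF_2$. Hence reduction of
$b^2w$ is an injective homomorphism $\cH_2\to M(\FF_2)$.

Altogether $(4r)^{m+1}=|\cH|\le|\epsilon(\cH)|\,r^{m+1}2^{m+1}$. So
$\epsilon(\cH)=M(\FF_2)$, which proves the first claim.

The three homomorphisms above are $\cD$-invariant. So $\cD$ acts unipotently on the
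$\FF_2$-vector space $\cH$. An element acting trivially on $\cH$ acts on $U_\Omega$
by a translation. An element acting trivially on $U_\Omega$ has order at most $2$
on $Y_\Omega$. This proves the second claim.
\end{proof}

\subsection{Monodromy of the Lang covering}

Only two of the $2^{m+1}$ sequences in $M(\FF_2)$ are constant. By Lemma~\ref{two},
Prop.~\ref{good} therefore follows from the next statement.

\begin{prop}
If a component $Y_0$ contains a point $\eta\in Y_\Omega$ whose sequence $\epsilon$
is not constant, then $Y_0$ is good.
\end{prop}

\begin{proof}
\emph{Step 1: the reduction of $\eta$.}
Since $\phi$ is primitive, the nonconstant sequences in $M(\FF_2)$ form two orbits
under the shift: those in $M_\phi$ and the others. Let $\mu\in\{\phi,\psi\}$ have
degree $d$, and consider the coefficient of $t^{d-1}$ in the remainder of $t^j$
modulo $\mu$. As a sequence in $j$, it satisfies the recurrence given by $\mu$ and
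begins with $d-1$ zeros followed by $1$. So the two choices of $\mu$ represent the
two orbits.

Hence we can choose $\mu$ and $j_0$ so that the remainders $R_j$ of $t^{j+j_0}$
modulo $\mu$ satisfy
$$
R_{j+1}=tR_j+\epsilon_j\mu.
$$
The polynomials $R_0,\dots,R_{n-1}$ are distinct. Put
$$
I=\{0\le j<n:\epsilon_j=1\}=\{0\le j<n:\deg R_j=d-1\}.
$$
There is one $i\in I$ with $R_i=t^{d-1}$. For the other $j\in I$, the polynomial
$R_j$ has at least two terms.

For $R\in\FF_2[t]$, let $R[x]$ be the additive polynomial obtained by replacing
$t^l$ with $x^{r^l}$. Choose $x\in\Omega_0$ with $\mu[x]=\rho$. It is
transcendental over $k$. By \eqref{rec}, the periodic sequence
$c_j=\bar u_j+R_j[x]^r$ satisfies $c_{j+1}=c_j^r+e$. So $c_j\in k$, and
\begin{equation}\label{ubar}
\bar u_j=R_j[x]^r+c_j,\qquad\text{in particular}\quad \bar u_i=x^{r^d}+c_i.
\end{equation}
The group $\Aut(\Omega_0/k(x))$ acts on $\bar P_j$ by the sign character $\sigma_j$
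of the covering $y^2+y=\bar u_j^3$ of the $x$-line. By Lemma~\ref{degree}, this
covering has genus $1$ for $j=i$ and larger genus for the other $j\in I$. Therefore
\begin{equation}\label{distinct}
\sigma_j\ne\sigma_i\qquad(j\in I,\ j\ne i).
\end{equation}

If $j\notin I$, then $|v_j|\le1$, and the $j$-th coordinate of
$\overline{\Phi(\eta)}$ is $0$ by Lemma~\ref{local}. If $j\in I$, then $|v_j|>1$.
So $\bar Q_j=0$, and that coordinate is $-F\bar P_j$.

\emph{Step 2: monodromy over the residue field.}
Let $\cL=k(x,\bar P_j:j\in I)$, a multiquadratic extension of $k(x)$, and let
$\cG=\Aut(\Omega_0/\cL)$. For $j\in I$, choose $\Xi^{(j)}\in E^n(\Omega_0)$ such
that $\Lambda\Xi^{(j)}$ has $j$-th coordinate $-F\bar P_j$ and all other
coordinates $0$. We obtain homomorphisms
$$
\kappa_j:\cG\to G,\qquad\kappa_j(\tau)=\tau\Xi^{(j)}-\Xi^{(j)}.
$$

We claim that $\kappa_i$ is surjective. The preimage under $\Lambda$ of the $i$-th
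factor of $E^n$ is defined by $\Xi_{j+1}=F\Xi_j$ for $j\ne i$. The coordinate
$\Xi_{i+1}$ identifies it with $E$, so it is connected. As $F\bar P_i$ is a generic
point of $E$, the extension $k(\Xi^{(i)})/k(F\bar P_i)$ is Galois with group $G$, of
odd order. By \eqref{ubar}, $k(F\bar P_i)$ contains $x^{qr^d}$. So
$[\cL:k(F\bar P_i)]$ is a power of $2$. The two extensions are linearly disjoint,
and the claim follows.

Next we show that $\kappa=\sum_{j\in I}\kappa_j$ is surjective. If not, there is a
surjection $\chi:G\to\FF_\ell$, with $\ell$ an odd prime, such that
$\sum_j\chi\kappa_j=0$ in $\Hom(\cG,\FF_\ell)$. For
$\gamma\in\Aut(\Omega_0/k(x))$ we have
$\gamma^{-1}\Xi^{(j)}\in\sigma_j(\gamma)\Xi^{(j)}+G$, and hence
$$
\kappa_j(\gamma\tau\gamma^{-1})=\sigma_j(\gamma)\kappa_j(\tau).
$$
Thus $\chi\kappa_j$ lies in the $\sigma_j$-eigenspace for the conjugation action.
Eigenspaces for distinct characters are independent. So \eqref{distinct} forces
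$\chi\kappa_i=0$, a contradiction.

\emph{Step 3: lifting to $\Omega$.}
Choose $\Xi\in E^n(\Omega)$ with $\Lambda\Xi=\Phi(\eta)$. By Step 1, $\bar\Xi$
differs from $\sum_{j\in I}\Xi^{(j)}$ by an element of $G$. By Lemma~\ref{two},
there is $\nu$ such that all $2^\nu$-th powers in $\cD$ fix $\eta$.

Given $\tau\in\cG$, lift it to $\cD$, and let $\tau'$ be the $2^\nu$-th power of
the lift. Then $\tau'\Xi-\Xi$ lies in $G\subset E^n(k)$. So it equals its own
reduction, which is $2^\nu\kappa(\tau)$. By Step 2 these elements exhaust $G$, as
$|G|$ is odd. Hence all points of $\widetilde Y_0$ above $\eta$ are conjugate over
$k(a,b)$, and $\widetilde Y_0$ is connected.
\end{proof}

\section{Application: class numbers in the family}\label{application}

By Prop.~\ref{compare}, all the fields $K_\alpha$ have the same zeta function, and
so the same product $h_KR_K$. We now use Thm.~\ref{second} to divide this product
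between its two factors.

\begin{proof}[Proof of Thm.~\ref{main}]
Let $d$ divide $N$. As $G_s$ is cyclic, a point $P\in X\cap G_s$ satisfies
$d\mid\operatorname{ind}(P)$ if and only if $P\in dG_s$. We sum over the $d$
characters of $G_s/dG_s$ and apply Thm.~\ref{second}. The proportion of $P\in X'$
with $d\mid\operatorname{ind}(P)$ is then at most $1/d+2/\sqrt q$.

Multiply by $\log\ell$ and sum over the prime powers $d=\ell^\nu$ dividing $N$.
This gives
$$
\frac1{|X'|}\sum_{P\in X'}\log\operatorname{ind}(P)
\le\frac2{\sqrt q}\log N+\sum_{\ell\mid N}\frac{\log\ell}{\ell-1}.
$$
In the last sum, the primes $\ell\le\log N$ contribute at most $\log\log N+O(1)$ by
Mertens' theorem, and the others contribute $O(1)$.

For any $P\in X$ we have $0\le\log\operatorname{ind}(P)\le\log N\le2^m\log q$. So
passing from $X'$ to $X$ increases the mean by at most $\log q$. The points whose
abscissa is not in $\cA^*$ form a proportion $q^{-m}$ of $X$. Removing them
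increases the mean by $O(q^{-m}\log N)=O(1)$. Each $\alpha\in\cA^*$ is the abscissa
of two points of $X$, so Prop.~\ref{compare} gives
$$
\frac1{|\cA^*|}\sum_{\alpha\in\cA^*}\log h_{K_\alpha}
\le\frac2{\sqrt q}\log N+\log\log N+2\log q+O(1),
$$
with an absolute implied constant.

Every $K=K_\alpha$ has $|D_K|^{1/2}=q^{n+2}\ge N$ and
$h_KR_K=(q+1)N\ge|D_K|^{1/2}/q$. This proves both inequalities for the geometric
means. A member of the family with least class number satisfies both.
\end{proof}

\begin{remark}
By Markov's inequality, for fixed $q$ and $B>1$, a proportion at least $1-1/B-o(1)$
of the $\alpha\in\cA^*$ satisfy $h_{K_\alpha}\le|D_{K_\alpha}|^{B/\sqrt q}$ as
$m\to\infty$. To reach bounded class numbers by this argument, one would need the
factor $2/\sqrt q$ in Thm.~\ref{second} replaced by one tending to zero with $m$,
as fast as the reciprocal of the number of prime factors of $N$.
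\end{remark}

\begin{exam}
Over $\FF_q(T)$ there are infinitely many real quadratic fields with
$h_K\le|D_K|^{\vartheta+o(1)}$ and $R_K\ge|D_K|^{\vartheta'-o(1)}$, where
$$
\begin{array}{c|cccc}
q&8&16&2^8&2^{16}\\\hline
\vartheta&0.354&1/4&1/16&1/256\\
\vartheta'&0.146&1/4&7/16&127/256
\end{array}
$$
\end{exam}

\begin{exam}
The bound of Thm.~\ref{main} does not hold for every member of the family. Let
$q=32$, $m=3$ and $\phi=t^3+t+1$. Take $c=0$, and let $z$ be a nonzero root of
$x^8+x^4+x$. Then $C_\alpha$ is
$$
y^2+y=(x^8+x^2+x)^3.
$$
This curve and its points $\infty_\pm$ are defined over $\FF_2$.
Prop.~\ref{compare} with $q=2$ shows that $R_K$ divides $3\cdot129$, whereas
$h_KR_K=33\,(2^{35}+1)$.

In the same way, whenever $5\nmid n$, one can take for $W$ the set of roots of an
additive polynomial over $\FF_2$. Then $R_K\le3(2^n+1)$, and
$h_K\gg|D_K|^{2/5}$.
\end{exam}

\end{document}
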